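# The Beltrami operator on $L^2(dA/|y|)$ and the connectedness of the space of chord-arc curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Astala and González characterized chord-arc curves by the existence of a dilatation $\mu$ for which $\mathrm{Id}-\mu S$ is invertible on $L^2(dA/|y|)$. We determine exactly which dilatations have this property, and show that they form a contractible set. We also solve the problem that motivated their theorem: the space of chord-arc curves is path connected, both in the BMO topology of Riemann maps and in the BMO topology of arclength parametrizations.

## 1. Introduction

Write $z=x+iy$. Let $\mathbb H$ be the upper half-plane, $\langle g\rangle_E$ the mean of $g$ over $E$, and $\|\cdot\|_*$ the norm of $\mathrm{BMO}(\mathbb R)$ modulo constants. Put
$$\|\mu\|_C^2=\sup_{x_0\in\mathbb R,\,r>0}\frac1r\int_{B(x_0,r)}\frac{|\mu|^2}{|y|}\,dA,\qquad \|\mu\|=\|\mu\|_\infty+\|\mu\|_C .$$
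Let $\mathcal M=\{\mu:\|\mu\|_\infty<1,\ \|\mu\|_C<\infty\}$, with the topology of $\|\cdot\|$. Let $f^\mu$ be the quasiconformal map of $\mathbb C$ with dilatation $\mu$ that fixes $0$ and $1$. A *chord-arc curve* is a bilipschitz image of $\mathbb R$ in $\mathbb C$.

Let $S$ be the Beurling transform and $H=L^2(dA/|y|)$. As in [AG], we call $\mathrm{Id}-\mu S$ *invertible on $H$* if its inverse on $L^2(\mathbb C)$ satisfies
$$\|(\mathrm{Id}-\mu S)^{-1}\Phi\|_H\le C\|\Phi\|_H\quad\text{for all compactly supported }\Phi\in H. \tag{1.1}$$

Logarithms are defined as follows. Suppose $g\in L^1_{loc}(\mathbb R)$, $g\neq0$ a.e., and $\langle g\rangle_I\ne0$ for all intervals $I$. Take a continuous branch of $I\mapsto\log\langle g\rangle_I$, and let $\log g(x)$ be its limit as $I\ni x$ shrinks to $x$. This defines $\log g$ and $\arg g$ a.e., up to one additive constant.

The space of chord-arc curves has two standard models in real BMO.

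* The *conformal model* $\mathcal T$, used in [AZ, AG], consists of the functions $\log|\Psi'|$. Here $\Psi$ maps $\mathbb H$ conformally onto a domain bounded by a chord-arc curve, and $\Psi(\infty)=\infty$.
* The *arclength model* $\mathcal A$ of Coifman and Meyer [CM] consists of the functions $\arg\gamma'$, where $\gamma$ is an arclength parametrization of a chord-arc curve.

The two topologies are different [WM1].

### Previous results

Astala and González [AG] proved that $\mu S$ is bounded on $H$ exactly when $\|\mu\|_C<\infty$. Their main theorem says that a quasicircle analytic at $\infty$ is chord-arc if and only if it comes from *some* compactly supported $\mu\in\mathcal M$ satisfying (1.1). They showed that (1.1) holds when $f^\mu$ is bilipschitz, and for certain extensions of $\operatorname{sgn}(x)|x|^{1/K}$, $1<K<2$. They left open the characterization of the $\mu$ satisfying (1.1).

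Their stated motivation was the open problem of whether the space of chord-arc curves is connected. Semmes [S] had treated small dilatations. The larger space of Bishop–Jones quasicircles is connected, by means of the path $t\mu$ [AZ], and is contractible [FHS]. An example of Bishop, described in [AG], shows that $t\mu$ can leave the chord-arc class. Liu [L] recently characterized chord-arc weldings by the invertibility of an operator on BMOA, and records connectedness as still open. I know of no earlier solution of either problem.

### New results

For $p>1$, let $\mathcal R_p$ be the set of $\mu\in\mathcal M$ for which $f=f^\mu|_{\mathbb R}$ is locally absolutely continuous and, for some $B$,
$$\langle|f'|^p\rangle_I\le B\,|\langle f'\rangle_I|^p\quad\text{for all intervals }I. \tag{1.2}$$
Condition (1.2) says exactly that $f(\mathbb R)$ is chord-arc and that $|f'|$ satisfies the reverse Hölder inequality with exponent $p$. Put $\mathcal R=\bigcup_{p>1}\mathcal R_p$ and $\mathcal R^-=\{\mu\in\mathcal R:\mu=0\text{ on }\mathbb H\}$.

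**Theorem A.** *For $\mu\in\mathcal M$ the following are equivalent.*

*(a) $\mathrm{Id}-\mu S$ is invertible on $H$.*

*(b) $\mu\in\mathcal R_2$.*

*(c) There are measurable $\phi_t:\mathbb C\to[0,1]$, $0\le t\le1$, with $\phi_0=0$, $\phi_1=1$ and $\|\phi_t-\phi_s\|_\infty\le C|t-s|$, such that every $\mathrm{Id}-\phi_t\mu S$ is invertible on $H$.*

No compact support or analyticity at $\infty$ is assumed. The theorem shows in particular that the restriction $K<2$ above is sharp.

**Theorem B.** *The spaces $\mathcal T$ and $\mathcal A$ are path connected.*

**Theorem C.** *The sets $\mathcal R_p$ $(p>1)$ and $\mathcal R$ are open in $\mathcal M$. These sets and $\mathcal R^-$ are contractible.*

The main idea is to replace the constant $t$ in $t\mu$ by a periodic cutoff in a "clock" that measures the dilatation accumulated over larger scales. During long stretches of the clock, the resulting map behaves like $f^\mu$ or like the identity. Each transition between these behaviours costs a bounded factor, while each long stretch gains an exponentially small one.

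## 2. Tools

We use these standard properties of a quasiconformal map $f$ of $\mathbb C$ with dilatation bounded by $k<1$ (see [AIM]). It is quasisymmetric, with a power-type modulus depending only on $k$. For some $q_0(k)>2$ and all discs $B$,
$$\langle|Df|^{q_0}\rangle_B^{1/q_0}\le C(k)\operatorname{diam}f(B)/\operatorname{diam}B.$$
Also, $f^\mu$ depends continuously on $\mu\in L^\infty$, for locally uniform convergence.

We use the basic theory of Muckenhoupt weights. In particular, Gehring's lemma gives $\mathcal R_p=\bigcup_{q>p}\mathcal R_q$. We also quote four results.

* **(F1)** Every bilipschitz embedding $\mathbb R\to\mathbb C$ has a quasiconformal extension with dilatation in $\mathcal M$ [S, Lemma 4.11].
* **(F2)** A map $\Psi$ as in the definition of $\mathcal T$ is locally absolutely continuous on $\mathbb R$, with $|\Psi'|\in A_\infty$ (Lavrentiev; see [JK]). It has a quasiconformal extension with dilatation in $\mathcal M$ [AZ]. This dilatation therefore lies in $\mathcal R^-$.
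* **(F3)** If $u$ is real, $P>0$ and $e^{Pu}\in A_2$, then $\operatorname{dist}_{\rm BMO}(u,L^\infty)\le C_0/P$, with $C_0$ absolute [GJ].
* **(F4)** Let $w\in A_\infty$, and let $J_+,J_-$ be the right and left halves of $J$. For finite sums over dyadic intervals [GW],
$$\int\Big|\sum c_J(\chi_{J_+}-\chi_{J_-})\Big|^2w\le C_w\sum|c_J|^2\int_Jw .$$

For $J=[x-s,x+s]$ and $f=f^\mu$, put $x_J=x$, $B_J=B(x,2|J|)$, and
$$D_\mu(J)=\frac{f(x+s)-f(x-s)}{2s},\qquad \sigma_\mu(J)=\frac{f(x+s)-2f(x)+f(x-s)}{f(x+s)-f(x-s)} .$$
Then
$$D_\mu(J_\pm)=(1\pm\sigma_\mu(J))D_\mu(J),\qquad C(k)^{-1}\le|1\pm\sigma_\mu(J)|\le C(k). \tag{2.1}$$
This is a complex version of the dyadic product representation of weights in [FKP].

Let $\mathcal D(I)$ consist of $I$ and the intervals obtained from it by repeated bisection. A *partition* $\mathcal P$ of $I$ will always be obtained by finitely many bisections. The intervals that were bisected are its *split intervals*.

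For real $p\ne0$, say that $\mu$ satisfies $(R_p)$ with constant $B$ if
$$\sum_{J\in\mathcal P}\frac{|J|}{|I|}\left|\frac{D_\mu(J)}{D_\mu(I)}\right|^p\le B\quad\text{for all }I\text{ and all partitions }\mathcal P\text{ of }I.$$
For $p>1$ this is equivalent to local absolute continuity together with (1.2). One direction is Jensen's inequality. For the other, the piecewise linear interpolants of $f$ are bounded in $W^{1,p}(I)$. For $p<0$ and $\mu\in\mathcal R$, property $(R_p)$ implies (1.2) by Fatou's lemma.

## 3. A local estimate and a clock

Fix $k<1$ and a measurable $m:\mathbb C\to[0,1]$ with $\|m\|_C<\infty$. Call $\mu$ *dominated* if $|\mu|\le\min(m,k)$. In Sections 3 and 4, constants may depend on $k$ and on an upper bound for $\|m\|_C$.

For a small $\alpha=\alpha(k)\in(0,1/4)$, chosen below, set
$$W(z)=(1+|z|^2)^{\alpha-1}|y|^{-3\alpha},\qquad a(x,s)=\int_{\mathbb C} m(x+sz)^2W(z)\,dA(z).$$
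Then $W\in L^1$ and $\int_{|z|>R}W\lesssim R^{-\alpha}$. For $J=[x-s,x+s]$ put
$$a_J=a(x,s),\qquad \Delta_J(z)=\frac{s^2+|z-x|^2}{2s|\operatorname{Im}z|}\ge1 .$$
Thus $\Delta_J(z)$ is the hyperbolic cosine of the hyperbolic distance from $x+is$ to $\operatorname{Re}z+i|\operatorname{Im}z|$.

**Lemma 1.** *If $\mu,\nu$ are dominated and $|\mu-\nu|\le\varepsilon m\Delta_J^{\alpha/2}$, then*
$$|\sigma_\mu(J)-\sigma_\nu(J)|\le C\varepsilon\sqrt{a_J}. \tag{3.1}$$
*Moreover, every dominated $\mu$ satisfies*
$$|\sigma_\mu(J)|\le C\sqrt{a_J},\qquad \int_{B_J}|\bar\partial f^\mu|^2\le Ca_J|J|^2|D_\mu(J)|^2. \tag{3.2}$$

*Proof.* By affine invariance take $J=[-1,1]$, so $B_J=B(0,4)$. For $\zeta\in B(6i,1)$ define
$$w_1=|z-\zeta|^{2\alpha}|y|^{-3\alpha},\qquad w_0=w_1\Delta_J^{-\alpha}\le w_1 .$$
Each weight has the form $e^{\alpha g}$, where $\|g\|_{\mathrm{BMO}(\mathbb C)}$ is bounded by an absolute constant. By John–Nirenberg, $e^{\alpha_0g}\in A_2$ uniformly, for an absolute $\alpha_0>0$. Stein–Weiss interpolation with the unweighted isometry gives $\|S\|_{L^2(w_j)}\le C^{\alpha/\alpha_0}$. Choose $\alpha<\alpha_0$ so small that $kC^{\alpha/\alpha_0}<1$ and $3\alpha q_0/(q_0-2)<1$.

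Suppose $v\in W^{1,1}_{loc}(\mathbb C)$ and $\nabla v\in L^2(w_j)$. Then $\partial v-S\bar\partial v$ is an entire function in $L^2(w_j)$. It vanishes, since the $A_2$ condition bounds its mean over a disc $B$ by a constant times $w_j(B)^{-1/2}$, and $w_j(\mathbb C)=\infty$. Hence, for every dominated $\nu$,
$$\|\nabla v\|_{L^2(w_j)}\le C\|\bar\partial v-\nu\partial v\|_{L^2(w_j)}. \tag{3.3}$$

The mean of $|z-\zeta|^{2\alpha-2}$ over $\zeta\in B(6i,1)$ is at most $C(1+|z|^2)^{\alpha-1}$. We can therefore fix $\zeta$ with $\|m/(z-\zeta)\|_{L^2(w_1)}\le C\sqrt{a_J}$.

Since $f^\mu$ is an orientation-preserving homeomorphism,
$$u_\mu(z)=\log\frac{f^\mu(z)-f^\mu(\zeta)}{z-\zeta}$$
has a continuous branch on $\mathbb C\setminus\{\zeta\}$. On $A_r=\{r<|z-\zeta|<2r\}$, quasisymmetry and higher integrability give $\langle|\nabla u_\mu|^{q_0}\rangle_{A_r}^{1/q_0}\le C/r$. Thus $u_\mu\in W^{1,1}_{loc}(\mathbb C)$. Hölder's inequality gives $\int_{A_r}|\nabla u_\mu|^2w_1\le C\min(r^{2\alpha},r^{-\alpha})$, so $\nabla u_\mu\in L^2(w_1)$.

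We have $\bar\partial u_\mu-\mu\partial u_\mu=\mu/(z-\zeta)$. By (3.3),
$$\|\nabla u_\mu\|_{L^2(w_1)}\le C\sqrt{a_J}. \tag{3.4}$$
Since $\bar\partial f^\mu=(f^\mu-f^\mu(\zeta))\bar\partial u_\mu$ and $w_1\gtrsim1$ on $B_J$, this proves the second part of (3.2).

The function $v=u_\mu-u_\nu$ satisfies
$$\bar\partial v-\nu\partial v=(\mu-\nu)\Big(\partial u_\mu+\frac1{z-\zeta}\Big).$$
The hypothesis, (3.3) and (3.4) give $\|\nabla v\|_{L^2(w_0)}\le C\varepsilon\sqrt{a_J}$. On $B_J$ we have $w_0\simeq|y|^{-2\alpha}$, and $\int_{B_J}|y|^{2\alpha}|z-x_0|^{-2}dA\le C$ for $x_0\in J$. Consequently
$$|v(x_0)-\langle v\rangle_{B_J}|\le C\int_{B_J}\frac{|\nabla v|}{|z-x_0|}\,dA\le C\varepsilon\sqrt{a_J}\qquad(x_0\in J).$$

Finally put
$$F_\mu(z)=\frac{f^\mu(z)-f^\mu(\zeta)}{f^\mu(0)-f^\mu(\zeta)}=(1-z/\zeta)\,e^{u_\mu(z)-u_\mu(0)} .$$
Quasisymmetry gives $|F_\mu(\pm1)|\le C$ and $|F_\mu(1)-F_\mu(-1)|\ge1/C$, and likewise for $\nu$. The inequality $|e^b-e^c|\le\max(|e^b|,|e^c|)|b-c|$ gives $|F_\mu(\pm1)-F_\nu(\pm1)|\le C\varepsilon\sqrt{a_J}$. Since
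$$\sigma_\mu(J)=\frac{F_\mu(1)-2+F_\mu(-1)}{F_\mu(1)-F_\mu(-1)},$$
(3.1) follows. Taking $\nu=0$ and $\varepsilon=1$ gives the first part of (3.2). ∎

Define the clock by
$$G(x,s)=\int_s^1a(x,r)\frac{dr}r+\int_1^\infty\big(a(x,r)-a(0,r)\big)\frac{dr}r,\qquad \tau(J)=\min_{x\in J}G(x,|J|).$$

**Lemma 2.** *There are $c,C,\eta_0>0$ such that, for all intervals $I,J$ and all partitions $\mathcal P$ of $I$:*

*(i) $\sum_{K\in\mathcal D(I)}a_K|K|\le C|I|$;*

*(ii) $c\,a_J\le\tau(J_\pm)-\tau(J)\le C$;*

*(iii) $|G(x,|y|)-\tau(J)|\le C(1+\log\Delta_J(x+iy))$ for $y\neq0$;*

*(iv) $\sum_{K\in\mathcal P}|K|\,e^{\eta_0(\tau(K)-\tau(I))}\le C|I|$.*

*Proof.* Clearly $a\le C$. The formula
$$a(x,s)=s^\alpha\int m(w)^2(s^2+|w-x|^2)^{\alpha-1}|\operatorname{Im}w|^{-3\alpha}\,dA(w)$$
gives $|\nabla a|\le Ca/s$. Hence $a(x,s)\simeq a_J$ for $x\in J$ and $|J|/2\le s\le|J|$. It also follows that $G$ is well defined, with $\partial_sG=-a/s$ and $|\partial_xG|\le C/s$. So $G$ is Lipschitz for the hyperbolic metric. These facts give (ii) and (iii).

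Next we show
$$\int_I\int_0^{|I|}a(x,s)\frac{ds}s\,dx\le C|I|, \tag{3.5}$$
which implies (i). For fixed nonreal $z$, the map $(x,s)\mapsto x+sz$ carries $dx\,ds/s$ to $dA/|y|$ on a half-plane. So $m\chi_{B_I}$ contributes at most $\|W\|_1\int_{B_I}m^2/|y|\le C|I|$. The remaining part of $m$ contributes at most $\int_{|z|>|I|/s}W\le C(s/|I|)^\alpha$ to $a(x,s)$. This proves (3.5).

For $x\in K\in\mathcal D(I)$ we have $\tau(K)-\tau(I)\le C+\int_0^{|I|}a(x,s)\,ds/s$. By (3.5) and Chebyshev's inequality, there is a constant $L>0$ such that the maximal $K\in\mathcal D(I)$ with $\tau(K)>\tau(I)+L$ cover at most half of $I$. By (ii), they satisfy $\tau(K)\le\tau(I)+L+C$. Iterating, the intervals with $\tau(K)-\tau(I)>j(L+C)$ cover measure at most $2^{-j}|I|$. This gives (iv). ∎

## 4. The deformation

Let $\mu,\nu$ be dominated and put $Z(J)=D_\nu(J)/D_\mu(J)$. By (2.1), with $\sigma_\mu,\sigma_\nu$ evaluated at $J$,
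$$\frac{Z(J_\pm)}{Z(J)}=1+z_\pm,\qquad z_\pm=\pm\frac{\sigma_\nu-\sigma_\mu}{1\pm\sigma_\mu},\qquad z_++z_-=-\frac{2\sigma_\mu(\sigma_\nu-\sigma_\mu)}{1-\sigma_\mu^2}.$$
Say that $\nu$ is *$\varepsilon$-close to $\mu$ at $J$* if $|\sigma_\nu(J)-\sigma_\mu(J)|\le\varepsilon\sqrt{a_J}$. In that case (2.1) and (3.2) give
$$|1+z_\pm|\simeq1,\qquad |z_\pm|\le C\varepsilon\sqrt{a_J},\qquad |z_++z_-|+|z_\pm|^2\le C\varepsilon a_J . \tag{4.1}$$

**Lemma 3.** *Suppose $\nu$ is $\varepsilon$-close to $\mu$ at every split interval of a partition $\mathcal P$ of $I$. Write $T_J=\tau(J)-\tau(I)\geq 0$.*

*(i) For every real $r$ there is $C_r$, independent of $\varepsilon$, such that*
$$\sum_{J\in\mathcal P}\frac{|J|}{|I|}\left|\frac{Z(J)}{Z(I)}\right|^re^{-C_r\varepsilon T_J}\le1 .$$

*(ii) Let $p,q$ be real with $q/p>1$, and let $\mu$ satisfy $(R_q)$ with constant $B$. There are $\varepsilon_0,\eta,C>0$, depending also on $p,q,B$, such that for $\varepsilon\le\varepsilon_0$,*
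$$\sum_{J\in\mathcal P}\frac{|J|}{|I|}\left|\frac{D_\nu(J)}{D_\nu(I)}\right|^pe^{\eta T_J}\le C .$$

*Proof.* When $|1+z|\simeq1$, we have $|1+z|^r\le1+r\operatorname{Re}z+C(r)|z|^2$. So at a split interval $J$, (4.1) gives $\frac12\sum_\pm|1+z_\pm|^r\le e^{C'(r)\varepsilon a_J}$. By Lemma 2(ii), if $C_r$ is large enough, none of the bisections increases the sum in (i). That sum starts at $1$.

For (ii), define $\kappa$ by $p/q+2/\kappa=1$. Put $\eta=\eta_0/(2\kappa)$ and $\varepsilon_0=\kappa\eta/C_{p\kappa}$. Apply Hölder's inequality, with exponents $q/p,\kappa,\kappa$, to the three factors
$$\left|\frac{D_\mu(J)}{D_\mu(I)}\right|^p,\qquad \left|\frac{Z(J)}{Z(I)}\right|^pe^{-\eta T_J},\qquad e^{2\eta T_J}.$$
They are controlled by $(R_q)$, part (i), and Lemma 2(iv), respectively. ∎

For $N\ge1$ and $0\le t\le1$ define
$$\lambda_t(g)=t(N+1)-\operatorname{dist}(g,2N\mathbb Z),\qquad \phi_t(x+iy)=\min\big\{1,\max\{0,\lambda_t(G(x,|y|))\}\big\}.$$
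Then $\phi_0=0$, $\phi_1=1$ and $|\phi_t-\phi_s|\le(N+1)|t-s|$. In particular, $(t,\mu)\mapsto\phi_t\mu$ is continuous on $[0,1]\times\mathcal M$. The functions $\phi_t$ depend only on $m,k,N$.

**Proposition 4.** *Let $q/p>1$ and $B\geq 1$. There are $N_0$ and $B'$, depending only on $p,q,B,k,\|m\|_C$, with the following property. If $\mu$ is dominated and satisfies $(R_q)$ with constant $B$, then $\phi_t\mu$ satisfies $(R_p)$ with constant $B'$ for all $N\ge N_0$ and all $t\in[0,1]$.*

*Proof.* Put $\nu=\phi_t\mu$, and take $\varepsilon_0,\eta$ from Lemma 3(ii). For $J\in\mathcal D(I)$ let
$$\omega(I,J)=\frac{|J|}{|I|}\left|\frac{D_\nu(J)}{D_\nu(I)}\right|^pe^{\eta(\tau(J)-\tau(I))}.$$
Note that $\omega(I,J)=\omega(I,K)\,\omega(K,J)$.

*Step 1: away from the transitions.* Suppose $\lambda_t(\tau(J))>R>1$. The function $\lambda_t$ is $1$-Lipschitz, so $|G(x,|y|)-\tau(J)|>R-1$ wherever $\phi_t\ne1$. Lemma 2(iii) then gives
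$$|\nu-\mu|\le Ce^{-cR}m\Delta_J^{\alpha/2}.$$
By Lemma 1, for a sufficiently large $R$ independent of $N$ and $t$, $\nu$ is $\varepsilon_0$-close to $\mu$ at $J$. In the same way, $\nu$ is $\varepsilon_0$-close to $0$ at $J$ whenever $\lambda_t(\tau(J))<-R$. Fix such an $R$.

*Step 2: one zone.* The function $\lambda_t$ has slope $\pm1$ on each block $[jN,(j+1)N)$. Divide each block into at most three intervals, called *zones*, according to whether $\lambda_t>R$, $\lambda_t<-R$ or $|\lambda_t|\le R$.

Let $\mathcal Q$ be a partition of $K$ whose split intervals all have their $\tau$-values in one zone. We claim that
$$\sum_{J\in\mathcal Q}\omega(K,J)\le C_1, \tag{4.2}$$
with $C_1\ge1$ independent of $N$ and $t$.

For the first two kinds of zone, apply Lemma 3(ii), comparing $\nu$ with $\mu$ or with $0$. A zone of the third kind has length at most $2R$, so $\tau(J)-\tau(K)\le2R+C$ for $J\in\mathcal Q$. By (3.2), $\nu$ is $C$-close to $0$ at every interval. Lemma 3(i), with $r=p$ and comparison coefficient $0$, now gives (4.2).

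*Step 3: summation.* Let $\mathcal P$ be any partition of $I$. Put $\mathcal P_0=\{I\}$ and construct $\mathcal P_{j+1}$ from $\mathcal P_j$ as follows. Keep the members that belong to $\mathcal P$. Bisect every other member $K$ repeatedly, stopping on reaching either a member of $\mathcal P$ or an interval whose $\tau$-value is outside the zone of $\tau(K)$.

Eventually $\mathcal P_j=\mathcal P$. By (4.2),
$$\sum_{J\in\mathcal P_j}\omega(I,J)\le C_1^j .$$

Suppose $J\in\mathcal P$ first appears in $\mathcal P_j$. Since $\tau$ does not decrease under bisection, the ancestors of $J$ in $\mathcal P_0,\dots,\mathcal P_{j-1}$ have $\tau$-values in $j$ different zones. These zones occupy at least $j/3$ blocks, so $\tau(J)-\tau(I)\ge N(j-6)_+/3$. Therefore
$$\sum_{J\in\mathcal P}\frac{|J|}{|I|}\left|\frac{D_\nu(J)}{D_\nu(I)}\right|^p\le\sum_{j\ge0}C_1^je^{-\eta N(j-6)_+/3}\le8C_1^6,$$
as soon as $C_1e^{-\eta N/3}\le1/2$. ∎

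## 5. The conformal model and Theorem C

The holomorphic dependence of $\log (f^\mu)'$ on $\mu$ is known [WM1]. The local statement we need follows quickly from the estimates above.

**Lemma 5.** *Let $p>1$ and $\mu\in\mathcal R_p$. All $\nu$ in a neighbourhood of $\mu$ satisfy $(R_p)$ with a common constant, and*
$$\|\log(f^\nu)'-\log(f^\mu)'\|_*\le C\|\nu-\mu\|.$$

*Proof.* Fix $k\in(\|\mu\|_\infty,1)$ and let $\delta=\|\nu-\mu\|>0$ be small. Take $m=\max(|\mu|,|\nu|,|\nu-\mu|/\delta)$. Then $m\le1$, and $\|m\|_C$ is bounded independently of $\nu$. By Lemma 1, $\nu$ is $C\delta$-close to $\mu$ at every interval. Lemma 3(ii) gives the first assertion.

Let $\ell(J)$ be a continuous branch of $\log Z(J)$. Along the whole segment from $\mu$ to $\nu$ we have $|z_\pm|\le1/2$. By continuity in the coefficient, $\ell(J_\pm)-\ell(J)$ is thus the principal logarithm of $1+z_\pm$. By (4.1), it equals $\pm\beta_J+\beta'_J$, where $|\beta_J|\le C\delta\sqrt{a_J}$ and $|\beta_J'|\le C\delta a_J$.

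Sum these increments over the first $n$ generations of $\mathcal D(I)$ and let $n\to\infty$. Orthogonality of Haar functions, Fatou's lemma and Lemma 2(i) give
$$\big\langle|\log(f^\nu)'-\log(f^\mu)'-\ell(I)|\big\rangle_I\le\Big(\sum_{J\in\mathcal D(I)}\frac{|J|}{|I|}|\beta_J|^2\Big)^{1/2}+\sum_{J\in\mathcal D(I)}\frac{|J|}{|I|}|\beta'_J|\le C\delta,$$
with the additive constants of the logarithms chosen to match $\ell$. ∎

**Proof that $\mathcal T$ is path connected.** By (F2), every element of $\mathcal T$ equals $\log|(f^\mu)'|$ for some $\mu\in\mathcal R_q$, $q>1$, that vanishes on $\mathbb H$. Apply Proposition 4 with $m=|\mu|$ and $1<p<q$.

Each $\phi_t\mu$ lies in $\mathcal R_p$ and vanishes on $\mathbb H$. So $f^{\phi_t\mu}|_{\mathbb H}$ is a Riemann map, fixing $0,1,\infty$, onto a domain bounded by a chord-arc curve. By Lemma 5, $t\mapsto\log|(f^{\phi_t\mu})'|$ is a continuous path in $\mathcal T$ from $0$ to the given element. ∎

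**Proof of Theorem C.** Openness follows from Lemma 5. Hence a continuous map of a sphere into $\mathcal R_p$ is homotopic to a piecewise linear one, with finitely many vertex values $\mu_1,\dots,\mu_n$. Every coefficient in its image is dominated, with $m=\max_i|\mu_i|$ and $k=\|m\|_\infty<1$.

By Gehring's lemma, Lemma 5 and compactness, these coefficients satisfy $(R_q)$ for a common $q>p$ and with a common constant. By Proposition 4, $(t,\mu)\mapsto\phi_t\mu$ contracts the image to $0$ inside $\mathcal R_p$.

Thus $\mathcal R_p$ is path connected and all its homotopy groups vanish. An open subset of a Banach space with these properties is contractible [Pa]. The same argument applies to $\mathcal R$, since each of its compact subsets lies in some $\mathcal R_p$. It applies to $\mathcal R^-$ within the Banach space of coefficients vanishing on $\mathbb H$. ∎

## 6. The arclength model

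Reparametrization by arclength is not continuous in BMO. Instead we restore unit speed by adding fine zigzags, in the spirit of Nash–Kuiper corrugation.

We use an immediate consequence of the definition of the logarithm:

$(\ast)$ If $\langle g_1\rangle_I/\langle g_0\rangle_I\notin(-\infty,0]$ for all $I$, and $\operatorname{Re}(g_1/g_0)>0$ a.e., then $\arg g_1-\arg g_0$ is the principal argument of $g_1/g_0$, up to a constant.

Let $b=\arg\gamma'\in\mathcal A$. By (F1) there is $\mu\in\mathcal M$ such that $f^\mu|_{\mathbb R}$ equals $\gamma$ followed by a complex affine map. Since $\gamma$ is bilipschitz, $\mu$ satisfies $(R_q)$ for every real $q\neq0$.

Take $m=|\mu|$ and $f_t=f^{\phi_t\mu}|_{\mathbb R}$. By Proposition 4, for all large $N$,
$$\langle|f_t'|^2\rangle_I^{1/2}\le B|\langle f_t'\rangle_I|, \tag{6.1}$$
where **$B$ is independent of $N$**. Write $\log f_t'=u_t+ib_t$. By Lemma 5, both terms are continuous in BMO. Modulo constants, $u_0=u_1=b_0=0$ and $b_1=b$.

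**Step 1: making the speed bounded.** By John–Nirenberg, choose $\delta>0$ such that
$$\|w\|_*<\delta\quad\Longrightarrow\quad\big\langle|e^{w-\langle w\rangle_I}-1|^2\big\rangle_I^{1/2}\le\frac1{2B}\quad\text{for all }I .$$
Choose $P>\max(1,C_0/\delta)$. Now fix $N$ so large that Proposition 4 also applies with $(p,q)=(P,2P)$ and $(-P,-2P)$. Then $|f_t'|^P\in A_2$, so (F3) gives $\operatorname{dist}_{\rm BMO}(u_t,L^\infty)<\delta$ for every $t$.

Each $t$ therefore has a neighbourhood on which one bounded real function approximates $u_t$ within $\delta$ in BMO. Subtracting a constant makes that function nonpositive. Near $t=0$ and $t=1$ we use the function $0$. A finite partition of unity gives a continuous path $v_t\in L^\infty$ with
$$v_t\le0,\qquad v_0=v_1=0,\qquad\|v_t-u_t\|_*<\delta .$$

Put $g_t=e^{v_t+ib_t}=f_t'e^w$, where $w=v_t-u_t$. By (6.1) and Cauchy–Schwarz,
$$\big\langle|e^{-\langle w\rangle_I}g_t-f_t'|\big\rangle_I\le\tfrac12|\langle f_t'\rangle_I| .$$
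It follows that $\langle|g_t|\rangle_I\le(2B+1)|\langle g_t\rangle_I|$, and $(\ast)$ gives $\arg g_t=b_t$. The $v_t$ are uniformly bounded, so for some $c>0$,
$$c\le|g_t|\le1\ \text{ a.e.},\qquad|\langle g_t\rangle_I|\ge c\quad\text{for all }t,I. \tag{6.2}$$

**Step 2: making the speed one.** Let $\theta_t=\arccos e^{v_t}\in[0,\pi/2)$. This path is continuous in $L^\infty$, and $\theta_0=\theta_1=0$. We construct one measurable function $r:\mathbb R\to\{-1,1\}$ such that
$$F_{t,\lambda}=e^{ib_t}(\cos\theta_t+i\lambda r\sin\theta_t)$$
satisfies
$$|\langle F_{t,\lambda}\rangle_I|\ge c/4\quad\text{for all }I\text{ and all }t,\lambda\in[0,1]. \tag{6.3}$$

Put $\varepsilon=c/4$. Choose a finite set $Y\subset[0,1]$ such that each $t$ has an $s\in Y$ with $\|b_t-b_s\|_*+\|\theta_t-\theta_s\|_\infty\le\varepsilon$. For any choice of $r$,
$$\big\langle|F_{t,\lambda}-e^{i\langle b_t-b_s\rangle_I}F_{s,\lambda}|\big\rangle_I\le\varepsilon .$$
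So it suffices to obtain $|\langle F_{s,\lambda}\rangle_I|\ge c-2\varepsilon$ for $s\in Y$.

Call an open interval $I$ *good* if $\langle|b_s-\langle b_s\rangle_I|\rangle_I\le\varepsilon$ for all $s\in Y$, and *bad* otherwise. On a good interval, for any $r$,
$$|\langle F_{s,\lambda}\rangle_I|\ge\langle\cos\theta_s\rangle_I-\varepsilon\ge c-\varepsilon .$$

Let $E_n$ be the complement of the union of the bad intervals of length less than $1/n$, and put $E_0=\emptyset$. These closed sets increase. By Lebesgue's differentiation theorem they cover almost all of $\mathbb R$. Divide each $E_n\setminus E_{n-1}$ into countably many measurable *pieces* of diameter at most $\varepsilon/n$. A piece that meets a bad interval $I$ then has diameter at most $\varepsilon|I|$.

By Lyapunov's convexity theorem for nonatomic vector measures, we can choose $r=\pm1$ on each piece $E$ so that
$$\int_Er\,e^{ib_s}\sin\theta_s\,dx=0\quad\text{for all }s\in Y.$$
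Let $I$ be bad. The pieces contained in $I$ contribute nothing to the integral of $re^{ib_s}\sin\theta_s$ over $I$. The other pieces that meet $I$ lie within $\varepsilon|I|$ of its endpoints. Hence $|\langle re^{ib_s}\sin\theta_s\rangle_I|\le2\varepsilon$. By (6.2), $|\langle F_{s,\lambda}\rangle_I|\ge c-2\varepsilon$. This proves (6.3).

Now $F_{t,1}=e^{i(b_t+r\theta_t)}$ is unimodular. By (6.3), its primitive is an arclength parametrization of a chord-arc curve. Since (6.3) holds for all $\lambda$, the ratio $\langle F_{t,1}\rangle_I/\langle g_t\rangle_I$ avoids $(-\infty,0]$. Also $F_{t,1}/g_t=1+ir\tan\theta_t$. By $(\ast)$, $\arg F_{t,1}=b_t+r\theta_t$.

Thus $t\mapsto b_t+r\theta_t$ is a BMO-continuous path in $\mathcal A$ from $0$ to $b$. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem A

It suffices to prove (a)⇔(b). Then (b)⇒(c) follows from Gehring's lemma and Proposition 4, and (c)⇒(a) is trivial.

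We use the change of variables of [AIS, AG]. Let $f=f^\mu$, and let $\Phi\in L^2$ have compact support disjoint from $\mathbb R$. Define $v,u,U$ by
$$(v\circ f)\,\overline{\partial f}=\frac{\Phi}{1-|\mu|^2},\qquad u(\xi)=-\frac1\pi\int\frac{v(w)}{w-\xi}\,dA(w),\qquad U=u\circ f .$$
Then $\int_{f(E)}|v|^2\simeq\int_E|\Phi|^2$ for measurable $E$. The function $u$ is holomorphic near $f(\mathbb R)\cup\{\infty\}$. The chain rule gives $\nabla U\in L^2$ and $\bar\partial U-\mu\partial U=\Phi$. Hence
$$h:=(\mathrm{Id}-\mu S)^{-1}\Phi=\bar\partial U=(Sv\circ f)\,\bar\partial f+\frac\Phi{1-|\mu|^2}. \tag{7.1}$$

### (a) implies (b)

We first show that if $h\in H$, then $U|_{\mathbb R}$ is locally absolutely continuous and
$$\|U'\|_{L^2(\mathbb R)}\le\|h\|_H \tag{7.2}$$
(compare [AG, Theorem 3]). Mollification in $x$ does not increase $\|h\|_H$, so we may assume that $V=\partial_xU\in W^{1,2}(\mathbb C)$. The Fourier transform in $x$ turns $\bar\partial V=\partial_xh$ into $(\partial_y+\xi)\hat V=2\xi\hat h$. Thus
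$$\hat V(\xi,0)=2|\xi|\int_{\xi y<0}e^{-|\xi y|}\,\hat h(\xi,y)\,dy .$$
Cauchy–Schwarz gives $|\hat V(\xi,0)|^2\le\int|\hat h(\xi,y)|^2\,dy/|y|$, and (7.2) follows.

The constant in (1.1) is invariant under translations along $\mathbb R$ and dilations. So it suffices to prove (1.2), with $p=2$, for $I=[0,1]$, with a bound depending only on that constant and $\|\mu\|_\infty$.

Put $w_0=f(2i)$. By quasisymmetry, $f(B(2i,1))$ contains a disc $B(w_0,\rho)$ with $\rho\simeq1$. Choose $\Phi$ so that $v$ is the indicator of this disc. Then $\|\Phi\|_H\le C$, and $U=\rho^2/(f-w_0)$ on $\mathbb R$.

By (1.1) and (7.2), $f=w_0+\rho^2/U$ is locally absolutely continuous. On $[0,1]$ we have $|f'|=\rho^{-2}|f-w_0|^2|U'|\le C|U'|$. Hence $\int_0^1|f'|^2\le C=C|f(1)-f(0)|^2$.

### (b) implies (a)

By truncation and Fatou's lemma, it suffices to prove (1.1) for $\Phi$ as above. We use a martingale adapted to $f'$, as in [CJS]. A reverse Hölder condition plays a similar role in Pereyra's work on resolvents of dyadic paraproducts [Pe].

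Take $m=|\mu|$, and let $J,K$ range over the standard dyadic intervals. Lemma 2(i) and the Carleson embedding theorem give
$$\sum_Ja_J|J|\langle|g|\rangle_J^r\le C_r\|g\|_r^r\qquad(r>1). \tag{7.3}$$
Put $X_J=|D_\mu(J)|$ and $d_J=|J|X_J\simeq\operatorname{diam}f(B_J)$. Define
$$n_J^2=\frac1{|J|^2}\int_{B_J}|\Phi|^2\Big(\frac{|J|}{|y|}\Big)^{1/2}dA,\qquad t_J=\sum_{K\supseteq J}\frac{d_J}{d_K}\,\frac{X_J}{X_K}\,n_K .$$

**Step 1: a square sum.** Since $\sum_{J:\,z\in B_J}|J|^{-1/2}\lesssim|y|^{-1/2}$, we have $\sum|J|n_J^2\lesssim\|\Phi\|_H^2$. For the intervals $J\subset K$ of length $2^{-j}|K|$, quasisymmetry gives $d_J/d_K\lesssim2^{-\beta j}$ for some $\beta>0$, and $(R_2)$ gives $\sum_J|J|X_J^2\lesssim|K|X_K^2$. Minkowski's inequality in $j$ yields
$$\sum_J|J|t_J^2\lesssim\|\Phi\|_H^2. \tag{7.4}$$

**Step 2: local approximation.** Let $\xi_1,\xi_2$ be the images under $f$ of the endpoints of $J$, and put
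$$c_J=\frac{u(\xi_2)-u(\xi_1)}{\xi_2-\xi_1}=-\frac1\pi\int\frac{v(w)\,dA(w)}{(w-\xi_1)(w-\xi_2)} .$$
Let $v_J=v\chi_{f(B_J)}$ and $Q_J=\{x\in J,\ |J|/2<|y|\le|J|\}$. We claim that
$$|c_{J_+}-c_{J_-}|+\sup_{f(Q_J)}|S(v-v_J)-c_J|\lesssim t_J/X_J. \tag{7.5}$$

Let $x_0\in J$. Changing variables, and using Cauchy–Schwarz and $|y|\le|z-x_0|$, we get
$$\int\frac{|v_J(w)|\,dA}{|w-f(x_0)|}\lesssim|J|n_J\left(\int_{B_J}\Big(\frac{|z-x_0|}{|J|}\Big)^{1/2}\frac{\operatorname{Jac}f(z)\,dA}{|f(z)-f(x_0)|^2}\right)^{1/2}\lesssim|J|n_J .$$
The last step holds because, by quasisymmetry, $\operatorname{Jac}f/|f-f(x_0)|^2$ has bounded integral over each dyadic annulus centred at $x_0$. So $v_J$ contributes $O(n_J/X_J)$ to each of $c_J$ and $c_{J_\pm}$.

For $\xi,\xi'\in f(J\cup Q_J)$ and $w\notin f(B_J)$, quasisymmetry gives
$$\left|\frac1{(w-\xi)(w-\xi')}-\frac1{(w-f(x_J))^2}\right|\lesssim\frac{d_J}{|w-f(x_J)|^3}.$$
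The discs $B_K$, $K\supseteq J$, are nested and exhaust $\mathbb C$. Also $\int_{f(B_K)}|v|\lesssim d_K|K|n_K$. Therefore
$$d_J\int\frac{|v-v_J|\,dA}{|w-f(x_J)|^3}\lesssim\sum_{K\supsetneq J}\frac{d_J|K|n_K}{d_K^2}\le\frac{t_J}{X_J}.$$
Thus $c_J$, $c_{J_\pm}$ and the values of $S(v-v_J)$ on $f(Q_J)$ all lie within $Ct_J/X_J$ of $S(v-v_J)(f(x_J))$. This proves (7.5).

**Step 3: reduction to the boundary.** On $f(Q_J)$ write $Sv=Sv_J+(S(v-v_J)-c_J)+c_J$. Estimate the three terms by the $L^2$ isometry, (7.5) and (3.2), respectively:
$$\int_{Q_J}|Sv\circ f|^2|\bar\partial f|^2\lesssim|J|^2\big(n_J^2+t_J^2+a_JX_J^2|c_J|^2\big).$$
On $\mathbb R$, the function $U$ is locally absolutely continuous, with $U'=(u'\circ f)f'$. Moreover $X_J|c_J|=|\langle U'\rangle_J|$. Divide the last display by $|J|$ and sum. By (7.1), (7.3) and (7.4),
$$\|h\|_H^2\lesssim\|\Phi\|_H^2+\|U'\|_{L^2(\mathbb R)}^2. \tag{7.6}$$

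**Step 4: the boundary estimate.** Put $\delta_J=(c_{J_+}-c_{J_-})/2$ and $\sigma_J=\sigma_\mu(J)$. Then $|\delta_J|\lesssim t_J/X_J$. The identity $2c_J=(1+\sigma_J)c_{J_+}+(1-\sigma_J)c_{J_-}$ gives
$$c_{J_\pm}-c_J=(\pm1-\sigma_J)\delta_J.$$
Along the dyadic intervals containing $x$, we have $c_J\to u'(f(x))$ as $|J|\to0$. Also $c_J\to0$ as $|J|\to\infty$, since $u$ is bounded on $f(\mathbb R)$. Hence $u'\circ f$ is the a.e. limit of $\Sigma_1-\Sigma_2$, where
$$\Sigma_1=\sum\delta_J(\chi_{J_+}-\chi_{J_-}),\qquad\Sigma_2=\sum\sigma_J\delta_J\chi_J,$$
and the sums run over $J\subset[-2^n,2^n]$ with $|J|\ge2^{-n}$.

By Gehring's lemma, $\mu\in\mathcal R_q$ for some $q>2$. In particular $|f'|^2\in A_\infty$. By (F4) and (1.2),
$$\|f'\Sigma_1\|_2^2\lesssim\sum|\delta_J|^2|J|X_J^2\lesssim\sum|J|t_J^2 .$$

Let $q'<2$ be the exponent conjugate to $q$, and let $g\in L^2(\mathbb R)$. Hölder's inequality gives $\langle|f'g|\rangle_J\lesssim X_J\langle|g|^{q'}\rangle_J^{1/q'}$. Use (3.2), Cauchy–Schwarz, and (7.3) with $r=2/q'$:
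$$\int|f'\Sigma_2\,g|\lesssim\sum|J|\,t_J\sqrt{a_J}\,\langle|g|^{q'}\rangle_J^{1/q'}\lesssim\Big(\sum|J|t_J^2\Big)^{1/2}\|g\|_2 .$$

By duality, Fatou's lemma and (7.4), $\|U'\|_2\lesssim\|\Phi\|_H$. Inserting this in (7.6) proves (1.1). ∎

## References

[AG] K. Astala, M. J. González, *Chord-arc curves and the Beurling transform*, Invent. Math. 205 (2016); arXiv:1502.02181.

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.

[AIS] K. Astala, T. Iwaniec, E. Saksman, *Beltrami operators in the plane*, Duke Math. J. 107 (2001).

[AZ] K. Astala, M. Zinsmeister, *Teichmüller spaces and BMOA*, Math. Ann. 289 (1991).

[CJS] R. Coifman, P. Jones, S. Semmes, *Two elementary proofs of the $L^2$ boundedness of Cauchy integrals on Lipschitz curves*, J. Amer. Math. Soc. 2 (1989).

[CM] R. Coifman, Y. Meyer, *Lavrentiev's curves and conformal mappings*, Institut Mittag-Leffler, Report 5 (1983).

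[FHS] Y. Fan, Y. Hu, Y. Shen, *On strongly quasisymmetric homeomorphisms*, Ann. Acad. Sci. Fenn. Math. 42 (2017).

[FKP] R. Fefferman, C. Kenig, J. Pipher, *The theory of weights and the Dirichlet problem for elliptic equations*, Ann. of Math. 134 (1991).

[GJ] J. Garnett, P. Jones, *The distance in BMO to $L^\infty$*, Ann. of Math. 108 (1978).

[GW] R. Gundy, R. Wheeden, *Weighted integral inequalities for the nontangential maximal function, Lusin area integral, and Walsh–Paley series*, Studia Math. 49 (1974).

[JK] D. Jerison, C. Kenig, *Hardy spaces, $A_\infty$, and singular integrals on chord-arc domains*, Math. Scand. 50 (1982).

[L] T. Liu, *Conformal welding of chord-arc curves*, arXiv:2608.24745 (2026).

[Pa] R. Palais, *Homotopy theory of infinite dimensional manifolds*, Topology 5 (1966).

[Pe] M. C. Pereyra, *On the resolvents of dyadic paraproducts*, Rev. Mat. Iberoamericana 10 (1994).

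[S] S. Semmes, *Quasiconformal mappings and chord-arc curves*, Trans. Amer. Math. Soc. 306 (1988).

[WM1] H. Wei, K. Matsuzaki, *BMO embeddings, chord-arc curves, and Riemann mapping parametrization*, Adv. Math. 417 (2023); arXiv:2111.14312.
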